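\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\J}{\mathcal J}\newcommand{\tJ}{\widetilde{\mathcal J}}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}\newcommand{\cI}{\mathcal I}
\newcommand{\sP}{\mathsf P}\newcommand{\sQ}{\mathsf Q}\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}\newcommand{\sG}{\mathsf G}\newcommand{\sH}{\mathsf H}
\newcommand{\sE}{\mathsf E}
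\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Kos}{Kos}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Pic}{Pic}

\title{Opposite filtrations for all plane branches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the gap and perverse filtrations on the cohomology of the parabolic compactified Jacobian are opposite for every irreducible plane curve singularity, once the cohomological degree is replaced by the weight. The same holds for a class of reducible germs containing $y^n=x^m$ for all $m,n$. The case $(m,n)=1$ is due to Kivinen. We assume neither purity nor an affine paving. As a consequence, the Hilb-vs-Quot identity for a branch holds in each cohomological degree separately.
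\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The cohomology of the compactified Jacobian of a plane curve singularity carries two filtrations of different origin. The \emph{perverse filtration} comes from a versal deformation and governs the Hilbert schemes of the curve \cite{MY,MS}. The \emph{gap filtration} is elementary and governs the Quot schemes of the normalization. The Hilb-vs-Quot conjecture of Kivinen and Trinh \cite{KT}, which extends a conjecture of Cherednik, compares their virtual weight polynomials. For $y^n=x^m$ with $(m,n)=1$, Kivinen \cite[Theorem 1.1]{Kiv} proved more: the two filtrations are opposite. His argument uses an affine paving and generation by Chern classes, and neither is available for a general branch. In this note we prove that the filtrations are opposite for all branches.

Let $R=\C[[x,y]]/(f)$ be reduced, with $n=\dim R/xR<\infty$ and normalization $S$. For a composition $\nu$ of $n$, let $\J^\nu$ be the parabolic compactified Jacobian of \cite{KT}. Its points are fractional ideals $M$ with a $y$-stable flag of type $\nu$ in $M/xM$, modulo the group generated by uniformizers of the branches. The \emph{gap} of $M$ is $c(M)=\dim SM/M$. We write $\J^\nu_{\le r}$ and $\J^\nu_{=r}$ for the loci $c\le r$ and $c=r$, and put
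\[
 \sQ^{>r}H^*(\J^\nu)=\ker\bigl(H^*(\J^\nu)\to H^*(\J^\nu_{\le r})\bigr).
\]
Coefficients are rational. The perverse filtration $\sP$, recalled in \S\ref{sec:perverse}, is normalized by $1\in\sP_{\le0}$. Both are filtrations by mixed Hodge substructures. A mixed Hodge structure is \emph{Hodge--Tate} if all its Hodge types are of the form $(k,k)$.

Suppose that $\val(y)/\val(x)$ has the same value $a/b$, in lowest terms, on all branches. Choose integers with $ub+va=1$ and set
\begin{equation}\label{eq:toric}
 x'=x^uy^v,\quad z=y^b/x^a,\qquad\text{so that}\quad x=x'^{\,b}z^{-v},\quad y=x'^{\,a}z^{u}.
\end{equation}
The ring $R[x',z^{\pm1}]\subseteq S$ is a product of planar local rings. We call these, each with the function $x'$, the \emph{toric transforms} of $(R,x)$. Define \emph{single-sloped} germs inductively: $(R,x)$ is single-sloped if $n=1$, or if for some choice of $y$ its toric transforms are defined and single-sloped. The following germs are single-sloped.
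\begin{enumerate}
\item Every irreducible germ. Indeed, if $n>1$, the transform has smaller delta invariant or has $n=1$.
\item The germ $y^n=x^m$, for all $m,n\ge1$.
\item Every union of smooth branches transverse to $x=0$. For general $y$ the transform is the blow-up.
\end{enumerate}

\begin{thm}\label{thm:main}
Let $(R,x)$ be single-sloped, for instance irreducible. For every composition $\nu$ and all integers $i,k,r$, the groups $H^i(\J^\nu)$ and $H^i(\J^\nu_{\le r})$ are Hodge--Tate, and restriction is an isomorphism
\begin{equation}\label{eq:main}
 \sP_{\le k+r}\Gr^W_{2k}H^i(\J^\nu)\xrightarrow{\ \sim\ }\Gr^W_{2k}H^i(\J^\nu_{\le r}).
\end{equation}
In particular,
\[
 \Gr^W_{2k}H^i(\J^\nu)=\sP_{\le k+r}\Gr^W_{2k}H^i(\J^\nu)\oplus\sQ^{>r}\Gr^W_{2k}H^i(\J^\nu),
\]
and there are canonical isomorphisms
\begin{equation}\label{eq:graded}
 \gr^{\sP}_{k+r}\Gr^W_{2k}H^i(\J^\nu)\cong\gr^{\sQ}_r\Gr^W_{2k}H^i(\J^\nu)\cong\Gr^W_{2k}H^i_c(\J^\nu_{=r}).
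\end{equation}
\end{thm}

Whenever $H^*(\J^\nu)$ is pure, only $i=2k$ occurs, and we obtain Kivinen's statement verbatim, including the vanishing of odd cohomology. In general the weight cannot be replaced by the degree (Example \ref{ex:triple}). Corollary \ref{cor:hilb} gives the application to Hilbert schemes. We deduce nothing about link homology, since the ORS conjecture fails for a branch with two Puiseux pairs \cite{Su}. A different filtration opposite to $\sP$, the Lefschetz filtration, is treated in \cite{MY,Yuan}.

We expect the theorem to hold for all reduced germs, but we do not prove this. The missing germs are reducible ones whose branches at some stage have different slopes for every choice of $y$, as in $(y^2-x)(y^3-x)=0$.

The proof has two parts. In \S\ref{sec:nondeg} we treat germs like $y^n=x^m$ by torus localization, starting from Kivinen's theorem for their branches. In \S\S\ref{sec:sat}--\ref{sec:induction} we show that the theorem passes from the toric transforms to the germ itself. For this we turn it into a statement about perverse sheaves on the deformation space of the transform, and check that statement at a point covered by the first part.

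\subsection*{Acknowledgements and AI disclosure}
Besides \cite{Kiv}, the closest earlier work is Oblomkov's \cite{Ob}. He proves that the classes of the gap strata of a branch in the Grothendieck ring are polynomials in the affine line. The geometry in Lemma \ref{lem:sat} is his, and he traces the saturation map to Tsai. Our numerical input is the character formula of Boixeda Alvarez--Hameister--Ma and Kim--Oh \cite{BHM,KO1,KO2}. Lemma \ref{lem:homog} adapts Kivinen's idea of combining an inequality with an identity of characters. Lemma \ref{lem:sigma} is a form of Lieberman's trick, localization in families follows Laumon--Ng\^o \cite{LN}, and weight towers are due to Bondarko \cite{Bo}. This note was written by an AI model.

\section{The proof of the main theorem}
\subsection{The perverse filtration and multiplication by two}\label{sec:perverse}
A \emph{pair} $(C,D)$ is an integral projective curve $C$ with planar singularities, together with an effective Cartier divisor $D$ of embedding dimension at most one. We fix a smooth point $\infty\notin D$ and use it to identify compactified Jacobians of different degrees. Let $g$ be the arithmetic genus, $\widetilde C$ the normalization, and $n=\deg D$. Let $\J$ be the moduli space of torsion-free sheaves $M$ of rank one, and $\tJ$ that of complete chains
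\[
 M=M_0\supset M_1\supset\cdots\supset M_n=M(-D).
\]
The gap $c(M)$ is the length of $\cO_{\widetilde C}M/M$. If $C$ is rational and smooth outside one point with completed local ring $R$, and $D$ is cut out there by $x$, then $\tJ$ is identified with $\J^{(1,\dots,1)}$ by a bijective morphism \cite{Lau}.

Let $B$ be the smooth base of a versal family of pairs, and $\pi:\tJ_B\to B$ the resulting projective family. A generator of the algebra $\cO_D$ acts on $M|_D$, which gives a map $\J_B\to[\mathfrak{gl}_n/GL_n]$. This map is smooth: local deformations globalize, and locally $M$ is a free $\C[[x]]$-module with an arbitrary endomorphism $y$. Hence $\tJ_B$ is smooth. The direct image $\cS_D$ of $\Q$ along $\tJ_B\to\J_B$ is the pullback of the Grothendieck--Springer sheaf. The decomposition theorem gives
\[
 K:=\pi_*\Q\cong\bigoplus_{p=0}^{2g}K_p[-p-\dim B]
\]
with $K_p$ perverse and pure. The filtration $\sP_{\le p}H^*(\tJ)$ is the stalk of the summands of index at most $p$. Relative hard Lefschetz gives $K_{g-l}\cong K_{g+l}(l)$, and so
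\begin{equation}\label{eq:HL}
 \gr^\sP_{g-l}\Gr^W_{2k}H^i(\tJ)\cong\gr^\sP_{g+l}\Gr^W_{2k+2l}H^{i+2l}(\tJ).
\end{equation}

\begin{lem}\label{lem:support}
Every simple summand of $K_p$ has support $B$. Any family of pairs over a smooth base $B_1$ with $\tJ_{B_1}$ smooth defines the same filtration $\sP$.
\end{lem}
\begin{proof}
The fibers of $\pi$ have dimension $g$ \cite[\S4]{KL}, and $\Pic^0$ acts on them with affine stabilizers. By Ng\^o's inequality \cite[Proposition 7.2.2]{Ngo}, the codimension of a support is at most the total delta invariant of its general curve. The locus $\{\delta\ge l\}$ has codimension at least $l$ \cite{DH}, so a support is a component of such a locus. This condition does not involve $D$, so $D$ is reduced at a general point of the support. There $K$ is locally a sum of copies of the unflagged complex, which has full supports \cite[\S2]{MY}.

For the second claim, enlarge $B$ so that $\iota:B_1\to B$ is a closed embedding, of codimension $l$. Since both total spaces are smooth, the natural map $\iota^*K[-2l]\to\iota^!K$ is an isomorphism. The same then holds for each summand. Thus $\iota^*K_p[-l]\cong\iota^!K_p[l]$ lies in both ${}^pD^{\ge0}$ and ${}^pD^{\le0}$.
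\end{proof}

In particular, $\sP$ is the filtration used in \cite{Kiv}. Call a pair \emph{good} if $C$ is rational and the conclusions of Theorem \ref{thm:main} hold for $\tJ$. They then hold for $H^*(\J,\cS)$ for every direct summand $\cS$ of $\cS_D$, and hence for all partial flags.

Over the locus $B^\circ$ where $C$ is smooth and $D$ is reduced, $\tJ_B$ is an abelian scheme over the space of orderings of $D$. Let $Z$ be the normalization of the closure of the graph of multiplication by $2$. It has projections $p_1,p_2:Z\to\tJ_B$, with $p_1$ birational. Put $\sigma=p_{1*}p_2^*$. This is an endomorphism of $K$ as a complex of mixed Hodge modules.

\begin{lem}\label{lem:sigma}
The subspace $\sP_{\le p}H^*(\tJ)$ is the sum of the eigenspaces of $\sigma$ for $1,2,\dots,2^p$. Over a small ball $\Omega$ around any point of $B$,
\begin{equation}\label{eq:H1}
 p_2^*\eta=2p_1^*\eta\qquad\text{for all }\eta\in H^1(\tJ_\Omega,\Z).
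\end{equation}
\end{lem}
\begin{proof}
The endomorphism of $K_p$ induced by $\sigma$ is $2^p$ over $B^\circ$, hence everywhere by Lemma \ref{lem:support}. So the eigensummands of $K$ split its perverse filtration.

The locus $M=\cO_C$ is finite over $\Omega$, so $\eta$ vanishes on it. Thus $\eta$ vanishes on the zero section, which gives \eqref{eq:H1} over $B^\circ$. Finally, $H^1$ of a normal space injects into $H^1$ of a dense Zariski open subset.
\end{proof}

Call a point of $D$ \emph{nondegenerate} if its maximal ideal has generators $x,y$ with the following properties: $x$ is an equation of $D$; the pair $(\val x,\val y)=(b,a)$ is the same on all branches and is coprime; and $y^b/x^a$ takes distinct values on the branches. Reduced points of $D$ are nondegenerate.

\begin{lem}\label{lem:coprime}
Suppose that $C$ is rational and smooth outside $D$, and that all points $o\in D$ are nondegenerate and unibranch. Then $\tJ$ is a disjoint union of copies of the product of the local factors $\tJ_o$, and $\sP$ is the tensor product of their perverse filtrations. Each $H^*(\tJ_o)$ is pure and satisfies Theorem \ref{thm:main}.
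\end{lem}
\begin{proof}
The family of parametrizations $(\tau^{-b}x(\tau\varpi),\tau^{-a}y(\tau\varpi))$ joins the germ at $o$ to $y^b=x^a$. The cells of the affine paving of \cite{GKM} form bundles of affine spaces over the $\tau$-line, and the gap is constant on each cell. So the groups $H^*(\tJ_{o,\le r})$ form local systems, and $\sigma$ is an endomorphism of the local system $H^*(\tJ_o)$. The last assertion therefore follows from \cite[Theorem 1.1]{Kiv} at $\tau=0$.

The product decomposition is given by modifying $\cO_C$ at each $o$. Now move the points $o$ apart, keeping the germs fixed, so that $C$ degenerates to a line with one rational tail for each $o$. The family $\tJ$ extends over the versal deformation of this curve, using sheaves that are invertible at the separating nodes and have degree zero on each component. The extended family is projective with smooth total space \cite{MRV}. Along our degeneration it is topologically constant. Over the locus where the separating nodes persist, it is a union of products of versal families for the tails. The second claim of Lemma \ref{lem:support}, whose proof applies unchanged, now identifies $\sP$.
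\end{proof}

\subsection{Nondegenerate germs}\label{sec:nondeg}
\begin{prop}\label{prop:nondeg}
Suppose that $C$ is rational, all points of $D$ are nondegenerate, and the singular points outside $D$ are nodes. Then $(C,D)$ is good.
\end{prop}

Call the points of $D$ and the nodes \emph{special}, and index the branches through them by $\alpha=1,\dots,N$. Let $m_{\alpha\beta}$ be the intersection multiplicity of two branches, taken to be zero at different points. Choose a coordinate $\varpi$ on $\widetilde C\setminus\infty$, with value $\varpi_\alpha$ at the branch $\alpha$.

Let $\cQ=\coprod_r\cQ^r$ be the space of chains in which $M\subseteq\cO_{\widetilde C}$, with quotient of length $r$ supported at the special points. Let $X_\alpha$ act on $\cQ$ as multiplication by $\varpi-\varpi_\alpha$. Inverting the $X_\alpha$ gives a covering $\widehat\J\to\tJ$ with group $\Z^N$. Let $T$ be the torus that rescales the branches, modulo the scalars at each special point, and write $\xi_\alpha-\xi_\beta$ for its weights. Put
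\[
 \sA=H^*_T(\mathrm{pt})[X_1,\dots,X_N],\qquad \sB=\bigoplus_rH^T_*(\cQ^r),
\]
\[
 \Delta=\prod_{\alpha<\beta}(\xi_\alpha-\xi_\beta)^{m_{\alpha\beta}},\qquad
 \Delta_X=\prod_{\alpha<\beta}(X_\alpha-X_\beta)^{m_{\alpha\beta}}.
\]
Here $H^T_*$ is equivariant Borel--Moore homology. At each special point $y$ is equivalued. By \cite{GKM}, $\cQ^r$ is paved by bundles of affine spaces over smooth projective varieties, which depend only on the leading terms of $y$. So $\sB$ is pure, and free over $H^*_T(\mathrm{pt})$.

Let $(C^\flat,D^\flat)$ be obtained by separating all branches. Then $\cQ^T=\cQ^\flat$. By Lemma \ref{lem:coprime}, the two filtrations define a grading $\sH:=H_*(\tJ^\flat)=\bigoplus\sH_{s,k}$. Here $2k$ is the homological degree, the part $s\le r$ is $H_*(\tJ^\flat_{\le r})$, and the part $s>r$ annihilates $\sP_{\le k+r}$. This grading is a tensor product over the branches. For one branch $\cQ^r\cong\tJ_{\le r}$, so in general $H_*(\cQ^\flat)=\sH[X_1,\dots,X_N]$, with $\sH_{s,k}$ placed in length $r=s$. Localization gives
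\[
 \sH\otimes\sA\subseteq\sB\subseteq\sH\otimes\sA[\Delta^{-1}].
\]
In particular $\sB$ is Hodge--Tate. It is graded by $(r,k)$, where $X_\alpha$ has degree $(1,0)$ and the weights have degree $(0,-1)$. The right-hand side has a second grading $\rho$, in which $\sH_{s,k}$ has degree $s$, each $X_\alpha-1$ has degree $1$, and the weights have degree $0$. The gradings $r$ and $\rho$ define the same increasing filtration.

Let $\Kos(\sB)$ be the Koszul complex on the $X_\alpha-1$ and a basis of $H^2_T(\mathrm{pt})$, with generators of degrees $(1,0)$ and $(0,-1)$. Its part of length at most $r$ is a subcomplex, and
\begin{equation}\label{eq:koszul}
 \Gr^W_{-2k}H_{2k+e}(\tJ_{\le r})=H_e\bigl(\Kos(\sB)_{\le r}\bigr)_k .
\end{equation}
To see this, triangulate $\tJ$ compatibly with the gap. The simplicial chains of $\cQ$ form a free $\Q[X]$-module, with one generator of length $r$ for each open simplex in $\tJ_{=r}$. So the same Koszul construction, applied to the equivariant chains of $\cQ$, computes $H_*(\tJ_{\le r})$. It is built from algebraic maps and Gysin maps, so its spectral sequence is one of mixed Hodge structures. By purity of $\sB$ only the first differential can be nonzero. This proves \eqref{eq:koszul} and the Hodge--Tate property. For large $r$ it reads $\Gr^WH_*(\tJ)=\Tor^\sA(\sB,\Q)$, where $X_\alpha$ acts on $\Q$ by $1$.

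Write $\chi(Y;v)$ for the compactly supported weight polynomial, with $\chi(\mathbb A^1;v)=v$. The cell structure also shows that $\sB$ is finitely generated, and purity gives
\begin{equation}\label{eq:hilbert}
 \sum_{r,k}q^rv^k\dim\sB_{r,k}=\frac{\sum_rq^r\chi(\tJ_{=r};v)}{(1-q)^N(1-v^{-1})^{\dim T}}.
\end{equation}

\begin{lem}\label{lem:sandwich}
Put $\sG=\Delta^{-1}\sH\otimes\sA$. Then $\Delta_X\sG\subseteq\sB\subseteq\sG$.
\end{lem}
\begin{proof}
At the points of $D$, replace $y$ by $y+\tau\lambda_\alpha$ on the branch $\alpha$, for general constants $\lambda_\alpha$. For small $\tau\ne0$, the resulting curve $C_\tau$ is obtained from $C^\flat$ by joining the branches $\alpha$ and $\beta$ at $m_{\alpha\beta}$ nodes. Given a point of $\cQ^\flat$, choose a line in the two-dimensional fiber of $M$ at each node. This maps $\cQ^\flat\times\prod\mathbb P^1$ equivariantly to the Quot scheme for $C_\tau$. Each factor has class $\pm([0]-[\infty])/(\xi_\alpha-\xi_\beta)$.

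The two fixed points of a factor twist $M$ by a point $\varpi=w$ on the branch $\alpha$ or $\beta$. This twist is homotopic to multiplication by $\varpi-w$, because groups of local units are connected. As $\tau\to0$ it therefore specializes to $X_\alpha$ or $X_\beta$. So $h\times[\prod\mathbb P^1]$ specializes to $\pm h\Delta_X/\Delta$, which proves the first inclusion.

Next, order the branches and send a chain to its associated graded for the resulting filtration. By \cite[\S5]{KL}, this exhibits $\widehat\J$ as a disjoint union of bundles of affine spaces of dimension $\deg\Delta$ over the components of $\widehat\J^T$. Thus $\chi(\tJ;v)=v^{\deg\Delta}\chi(\tJ^\flat;v)$. By \eqref{eq:hilbert}, the modules $\sB$ and $\sG$ have the same rank over $\Q[X]$ in each degree $k$. Hence $\sB/\Delta_X\sG$ is $\Q[X]$-torsion. Since $(\sH\otimes\sA[\Delta^{-1}])/\sG$ is free over $\Q[X]$, we get $\sB\subseteq\sG$.
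\end{proof}

On modules, a hat denotes extension of scalars from $\Q[X]$ to $\Q[[X-1]]$. Let $\sigma_*$ be the transpose of $\sigma$.

\begin{lem}\label{lem:lift}
The action of $\sigma_*$ on $\Tor^\sA(\sB,\Q)$ is induced by an endomorphism of $\widehat\sB$ that is semilinear for $X\mapsto X^2$, $\xi\mapsto\xi/2$. This endomorphism preserves the decreasing filtration defined by $\rho$, and acts on the graded piece $(\rho,k)$ by $2^{\rho+k}$.
\end{lem}
\begin{proof}
The torus $T$ acts by tensoring with flat line bundles on $C$. These extend to nearby curves, so the action extends to $\tJ_\Omega$, for a small ball $\Omega\subset B$. It lifts to $Z$, with $p_1$ equivariant and $p_2$ equivariant through squaring. The covering $\widehat\J$ also extends over $\Omega$. By \eqref{eq:H1}, its pullback along $p_2$ is twice its pullback along $p_1$, as a $\Z^N$-torsor. So $p_{2*}p_1^!$ acts semilinearly on the equivariant chains of $\widehat\J$. The first claim follows from naturality of the spectral sequence behind \eqref{eq:koszul}.

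By Lemma \ref{lem:sandwich}, $\widehat\sG=\widehat\sB[\Delta^{-1}]\cap\widehat\sB[\Delta_X^{-1}]$. Our substitution multiplies $\Delta$ and $\Delta_X$ by units, so $\sigma_*$ preserves $\widehat\sG$. Its matrix in a basis of $\sH$ therefore has entries in $\widehat\sA$. An entry from $\sH_{s,k}$ to $\sH_{s',k'}$ has degree $k'-k$ in the weights, so it vanishes unless $k'\ge k$.

We claim that it also vanishes unless $s'-k'\ge s-k$. Take a versal deformation of $(C^\flat,D^\flat)$, and extend $x$ and $y$ near each branch so that $x$ remains an equation of the divisor. Adjoin parameters translating $y$ on each branch, and let $\Omega^\flat$ be a small ball in the resulting base. Gluing the branches through the maps $(x,y)$ gives a deformation of $(C,D)$, hence a map $\Omega^\flat\to\Omega$. The $T$-fixed locus over $\Omega^\flat$ is the family $\tJ^\flat$.

By localization, the twisted equivariant direct image on $\Omega^\flat$ restricts to that of the fixed locus with a cone killed by a power of $\Delta$. Hence the transpose of our matrix is the stalk of an element of total degree zero in
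\[
 \Hom^*(K^\flat,K^\flat)\otimes\widehat\sA[\Delta^{-1}].
\]
Here we have trivialized the covering on the fixed locus. This rescales a homogeneous basis of $\sH$ by monomials in $X$, which does not affect the argument. A morphism $K^\flat\to K^\flat[l]$ raises $\sP$ by at most $l$. With $l=2(k-k')$ this gives $s+k\le s'+k'+2(k-k')$, which is the claim.

Thus nonzero entries have $s'\ge s$, with equality only if $k'=k$. It remains to show that the diagonal block of $\sH_{s,k}$ is $2^{s+k}$ at $X=1$. This block is induced by an endomorphism of $K^\flat_{s+k}$. By Lemma \ref{lem:support} we may compute it at a general $\tau\in\Omega^\flat$. There each component of $\tJ_\tau$ has fixed locus the abelian variety $A=\Pic^0(C^\flat_\tau)$. The restriction $H^1(\J_\tau)\to H^1(A)$ is onto, as one sees by contracting an ample class with $H_1(\Pic^0(C_\tau))$. Classes $\eta$ of degree one lift uniquely to equivariant cohomology, since there are fixed points. By \eqref{eq:H1}, $\sigma(\eta\cdot h)=2\eta\cdot\sigma(h)$, and $\sigma(1)=1$. So $\sigma$ acts on $H^p(A)$ by $2^p$.
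\end{proof}

Let $\ini\sB\subseteq\sG$ be the module of initial forms of $\sB$, taken in lowest degree $\rho$. By Lemma \ref{lem:lift}, $\sigma_*$ acts on the spectral sequence $\Tor^\sA(\ini\sB,\Q)\Rightarrow\Tor^\sA(\sB,\Q)$, by $2^{\rho+k}$ in degree $(\rho,k)$. So the spectral sequence degenerates. By Lemma \ref{lem:sigma},
\begin{equation}\label{eq:annihilator}
 \text{the step $\rho>r$ of its abutment in degree $k$ is the annihilator of }\sP_{\le k+r}.
\end{equation}

\begin{lem}\label{lem:homog}
The submodule $\sB\subseteq\sG$ is homogeneous for $\rho$.
\end{lem}
\begin{proof}
We first reduce to two branches, following Chang--Skjelbred \cite{CS}. Being free over $H^*_T(\mathrm{pt})$, the module $\sB$ is the intersection of its localizations at the primes of height one. Only the primes $\xi_\alpha-\xi_\beta$ impose a condition. The fixed locus of the corresponding subtorus is a union of products, whose factors are the Quot scheme of the germ $\alpha\cup\beta$ and those of the other branches. The grading $\rho$ is a tensor product. So we may assume that there is one special point, with two branches.

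Write $\ch$ for the Hilbert series in the monomials $q^rt^{g-k}$, using $\rho$ in place of $r$ for $\ini\sB$. We claim that
\[
 (1-q)^2(1-t)\ch\sB\qquad\text{and}\qquad(1-q)^2(1-t)\ch(\ini\sB)
\]
are symmetric in $q$ and $t$. By \eqref{eq:annihilator}, the second equals
\[
 \sum_{i,p,k}(-1)^iq^{p-k}t^{g-k}\dim\gr^\sP_p\Gr^W_{2k}H^i(\tJ),
\]
which is symmetric by \eqref{eq:HL}. By \eqref{eq:hilbert}, the first equals $t^g\sum_rq^r\chi(\tJ_{=r};t^{-1})$. For a node outside $D$ this is $q+t-qt$. At a point of $D$ it depends only on the leading term, so we may take the germ $(y^b-c_1x^a)(y^b-c_2x^a)=0$. For this germ, the formula of \cite{BHM,KO1,KO2} states that
\[
 t^g\sum_rq^r\chi(\tJ_{=r};t^{-1})=\bigl\langle e_1[-(1-q)(1-t)X^{a,b}]^2\cdot1,\ h_1^{\,n}\bigr\rangle .
\]
See \cite[\S1.5(iii) and \S10]{Ob} for the formula in our lattice conventions. The right-hand side is a matrix coefficient of the elliptic Hall algebra acting on symmetric functions, and this action is symmetric in $q$ and $t$. This proves the claim.

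Put $\Phi=\ch(\ini\sB)-\ch\sB=\ch(\sG/\sB)-\ch(\sG/\ini\sB)$. By Lemma \ref{lem:sandwich}, $\sG/\sB$ is killed by powers of $X_1-X_2$ and $\xi_1-\xi_2$. So it is a finite $\Q[X_2]$-module, and $\sG/\ini\sB$ is its associated graded for a good $(X_2-1)$-filtration. The two modules have the same rank in each degree $k$. Their poles at $q=1$ therefore cancel, and $\Phi$ is a Laurent polynomial. By the claim,
\[
 (1-q)\Phi(q,t)=(1-t)\Phi(t,q),\qquad\text{hence}\qquad\Phi(q,1)=0.
\]
On the other hand, $\Phi/(1-q)$ records the dimensions of the cokernels of the injections
\[
 \sB\cap\sG_{\rho\le r}\longrightarrow\sB/(\sB\cap\sG_{\rho>r}).
\]
Its coefficients are nonnegative and it vanishes at $t=1$, so it is zero. All these injections are therefore bijective, which means that $\sB$ is homogeneous.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nondeg}]
By Lemma \ref{lem:homog}, the complex $\Kos(\sB)$ is graded by $\rho$, and $\Kos(\sB)_{\le r}$ is its summand $\rho\le r$. By \eqref{eq:koszul} and \eqref{eq:annihilator}, the group $\Gr^W_{-2k}H_*(\tJ_{\le r})$ maps isomorphically onto a complement of the annihilator of $\sP_{\le k+r}$. This is dual to \eqref{eq:main}.
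\end{proof}

\subsection{Saturation}\label{sec:sat}
Let $(C,D)$ be a rational pair. Let $o\in D$ be a point with coordinates $x,y$, where $x$ is an equation of $D$ and all branches have slope $a/b$. Adjoining $x'$ and $z^{\pm1}$ from \eqref{eq:toric} gives a partial normalization $C'\to C$. Put $E=\{x'=0\}$, and let $D'$ be obtained from $D$ by replacing its part at $o$ by $E$.

Let $(B',0)$ be the base of a versal deformation of $(C',D')$. We shrink it in the \'etale topology so that $x'$ and $z$ extend, and so that the divisor splits according to the points of $D'$. The simple summands of $\cS_{D'}$ then correspond to irreducible representations of a Young subgroup, and are absolutely simple.

For $\tau\in B'$, define $C_\tau$ by replacing the completion of $\cO_{C'_\tau}$ along $E_\tau$ by the closed subalgebra generated by $x$ and $y$. If $\psi_\tau$ is the characteristic polynomial of $z$ on $\cO_{E_\tau}$, the associated graded of this subalgebra for the $x'$-adic filtration is $\C[x,y]/(x^{a\deg E}\psi_\tau(y^b/x^a))$. Its Hilbert function is constant, so the pairs $(C_\tau,D_\tau)$ form a flat family. We may assume that this family is pulled back from $B$. From now on $\tJ$, $K$ and $\sigma$ denote the pullbacks to $B'$. The complex $K$ need no longer be pure.

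The \emph{saturation} of $M$ is $M^{\rm sat}=\cO_{C'_\tau}M$. The length $d(M)$ of $M^{\rm sat}/M$ is bounded, say by $\bar d$, and the loci $d(M)\le d$ are closed. Let $\tJ^d\subseteq\tJ$ be the locus $d(M)=d$. Saturation defines $\phi_d:\tJ^d\to\J'$, where $\pi':\J'\to B'$ is the relative compactified Jacobian of $C'$. On $\tJ^d$,
\begin{equation}\label{eq:additive}
 c(M)=d+c(M^{\rm sat}).
\end{equation}
Put $\cG_d=\phi_{d!}\Q$.

\begin{lem}\label{lem:sat}
Up to shift, each composition factor of the perverse cohomology of $\cG_d$ is $\cS\otimes L$, where $\cS$ is a simple summand of $\cS_{D'}$ and $L$ is a constant pure Hodge structure.
\end{lem}
\begin{proof}
We follow \cite[\S1.4]{Ob}. The flags away from $o$ only tensor $\cG_d$ with copies of their Springer sheaf, so we ignore them. Fix $M'\in\J'$ and put $V=M'/x'M'$. Then $z$ acts invertibly on $V$. By \eqref{eq:toric}, $\mathbb V=V[x'^{\pm1}]$ is a graded module over $A=\C[x,y]$, with $\deg x=b$ and $\deg y=a$.

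A chain with $M\subseteq M'$ has an associated graded chain $\bar M_\bullet$ in $\mathbb V$. By Nakayama's lemma, $M^{\rm sat}=M'$ if and only if the degree-zero part $U\subseteq V$ of $\bar M$ generates $V$ under $z$. Stratify $\tJ^d$ by the Hilbert functions of the $\bar M_i$ and the dimensions of the spaces $U_l=U+zU+\dots+z^lU$. On a stratum, $\phi_d$ factors as
\[
 M_\bullet\longmapsto(M',\bar M_\bullet)\longmapsto(M',U)\longmapsto M'.
\]

The first map is an iterated bundle of affine spaces. Indeed, split the filtration of $M'$ linearly over $\C[[x]]$, locally on $\J'$. Let $\mathfrak g$ be the graded Lie algebra of $\C[x^{\pm1}]$-linear endomorphisms of $\mathbb V$, and $\mathfrak i$ the stabilizer of $\bar M_\bullet$. As in \cite[\S4]{GKM}, lifting $\bar M_\bullet$ at order $l\ge1$ means solving an affine equation with linear part
\[
 \operatorname{ad}(y):(\mathfrak g/\mathfrak i)_l\longrightarrow(\mathfrak g/\mathfrak i)_{l+a}.
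\]
We must show that this map is onto. For the pairing given by the constant term of the trace, $\mathfrak i^\perp\subseteq\mathfrak i$. So a functional on the cokernel is an endomorphism of degree $-l-a$ that preserves $\bar M$ and commutes with $x$ and $y$. It kills $U$ for degree reasons. It commutes with $z$ and $x'$, so it is zero.

The second map is a fiber bundle with connected structure group. Consider the exact sequence $0\to F\to U\otimes A\to AU\to0$. The graded module $F$ is free, since $AU$ has depth one. The monomials of a given degree act on $U$ through consecutive powers of $z$, so the numbers $\dim U_l$ determine $F$ up to isomorphism. With $\mathfrak m=(x,y)$, we have $\mathbb V/AU=H^1_{\mathfrak m}(AU)$, while $H^2_{\mathfrak m}(A)$ lives in degrees at most $-a-b$. Hence
\[
 (\mathbb V/AU)_{\ge-b}\cong H^2_{\mathfrak m}(F)_{\ge-b}.
\]
The fiber consists of the chains $x^{-1}\bar M_\bullet/AU$ in this module. These are the chains of graded submodules with prescribed Hilbert functions such that $x$ maps the first term into the last. So the map is associated with a torsor for the connected group $\operatorname{Aut}(F)$, and its compactly supported direct images are constant.

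The third map is pulled back from the space of pairs $(z,U_\bullet)$ with $U_{l+1}=U_l+zU_l$, projected to $z\in GL(V)$. This condition depends only on the relative position of the flags $U_\bullet$ and $zU_\bullet$. So the constituents of the direct image are unipotent character sheaves. For $GL(V)$ these are the summands of the Grothendieck--Springer sheaf \cite{Lu}.
\end{proof}

Call these composition factors \emph{pieces}, and count them with multiplicity. A piece of $\cG_d$, placed in its degree, is a complex $\cS\otimes L[-i]$. It is pure of weight $-e$, where $e=i-\operatorname{wt}L$ is its \emph{excess}. The complex $K$ is built from the direct images of the pieces, in the order given by $d$. The next lemma reorders them by weight without losing track of the gap.

\begin{lem}\label{lem:tower}
There is a finite tower $\cdots\to K^{\ge e+1}\to K^{\ge e}\to\cdots\to K$, starting from zero, with cones
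\[
 K^e=\bigoplus\pi'_*\cS\otimes L[-i],
\]
summed over the pieces of excess $e$. For all $\tau$ and $r$, the restriction $K_\tau\to R\Gamma(\tJ_{\tau,\le r})$ extends to a map of towers. On cones it is the sum of the restrictions
\[
 R\Gamma(\J'_\tau,\cS)\otimes L[-i]\longrightarrow R\Gamma(\J'_{\tau,\le r-d},\cS)\otimes L[-i].
\]
\end{lem}
\begin{proof}
For a nonempty subset $I=\{i_0<\dots<i_l\}$ of $\{0,\dots,\bar d\}$, let $\cH_I\to B'$ be the projective family of chains $M'_{i_0}\subset\dots\subset M'_{i_l}$ on $C'_\tau$. Here the quotients are supported on $E_\tau$, and $\chi(M'_i)=\chi(M)+i$. For $I\subseteq I'$ there is a forgetful map $f:\cH_{I'}\to\cH_I$.

We use the $\infty$-categorical enhancement of mixed Hodge modules \cite{Tu}. Let $\mathscr C$ be the stable $\infty$-category of coherent systems of complexes $\cF_I$ on $\cH_I$, with maps $f^*\cF_I\to\cF_{I'}$ that are invertible when $\min I=\min I'$.

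For a complex $\cG$ on $\cH_{\{d\}}=\J'$, define $\cI_d\cG\in\mathscr C$ as follows. Its value at $I$ is zero if $\min I<d$. Otherwise, pull $\cG$ back to $\cH_{I\cup\{d\}}$ and push it forward to $\cH_I$. This is the relative right Kan extension \cite[\S4.3.2]{HTT} of the system of pullbacks of $\cG$ on the subposet $\{\min I=d\}$. That subposet has initial object $\{d\}$, and on it every $\cF\in\mathscr C$ is pulled back from $\{d\}$. Therefore
\begin{equation}\label{eq:adjunction}
 \Hom(\cF,\cI_d\cG)=\Hom(\cF_{\{d\}},\cG).
\end{equation}

Let $\cH_{I,\tau}^{\le r}$ be the closed locus in the fiber over $\tau$ where $c(M'_{i_l})+i_l\le r$. The function $c(M'_i)+i$ weakly increases along a chain, so these loci form a subdiagram. Define exact functors
\[
 \mathbf K(\cF)=\lim_I\,(\cH_I\to B')_*\cF_I,\qquad
 \mathbf K_\tau^{\le r}(\cF)=\lim_IR\Gamma(\cH_{I,\tau}^{\le r},\cF_I).
\]
Restriction gives a natural map $\mathbf K(\cF)_\tau\to\mathbf K^{\le r}_\tau(\cF)$. For $\cF=\cI_d\cG$, proper base change shows that both diagrams are right Kan extensions from $\{\min I=d\}$. So the limits are the values at $\{d\}$:
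\begin{equation}\label{eq:cofree}
 \mathbf K(\cI_d\cG)=\pi'_*\cG,\qquad\mathbf K^{\le r}_\tau(\cI_d\cG)=R\Gamma(\J'_{\tau,\le r-d},\cG).
\end{equation}

For a complex $\mathcal E$ on $\tJ$, define $\cF(\mathcal E)\in\mathscr C$ by pulling back to the space of chains $M\subseteq M'_{i_0}\subset\dots\subset M'_{i_l}$ and pushing forward to $\cH_I$. Here $M$ carries its flag, and $M'_{i_0}/M$ is supported at $o$. Pullback gives compatible maps
\[
 \pi_*\mathcal E\to\mathbf K(\cF(\mathcal E)),\qquad R\Gamma(\tJ_{\tau,\le r},\mathcal E)\to\mathbf K_\tau^{\le r}(\cF(\mathcal E)).
\]
The condition $M\subseteq M'$ is equivalent to $M^{\rm sat}\subseteq M'$. So if $\mathcal E$ is the extension by zero of $\Q$ on $\tJ^d$, then $\cF(\mathcal E)=\cI_d\cG_d$. For this $\mathcal E$ the two maps are isomorphisms, by \eqref{eq:additive} and \eqref{eq:cofree}. They are therefore isomorphisms for $\mathcal E=\Q$. Moreover, $\cF(\Q)$ is an iterated extension of the objects $\cI_d(\cS\otimes L[-i])$ attached to the pieces.

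Pullback and proper direct image do not increase weights, and there are no nonzero maps from weights $\le w$ to weights $>w$ \cite[\S4.5]{Sa}. By \eqref{eq:adjunction}, an extension between two of these objects therefore splits if the excess of the subobject is at most that of the quotient. Interchanging adjacent terms, we obtain a tower for $\cF(\Q)$ ordered by excess, whose cones are direct sums. Apply $\mathbf K$ and $\mathbf K_\tau^{\le r}$.
\end{proof}

\subsection{Passing through a toric transform}\label{sec:induction}
\begin{prop}\label{prop:step}
If $(C',D')$ is good, then so is $(C,D)$.
\end{prop}
\begin{proof}
Lemma \ref{lem:tower} gives a map of spectral sequences $\sE(\tau)\to\sE^{\le r}(\tau)$ of mixed Hodge structures. It converges to the restriction $H^*(\tJ_\tau)\to H^*(\tJ_{\tau,\le r})$, and $\sE_1(\tau)=\bigoplus_eH^*(K^e_\tau)$.

Since $K^e$ is pure of weight $-e$, any morphism $K\to K[2l](l)$ extends step by step to a morphism of towers. Choose such an extension of $\sigma$. A superscript $[p]$ will denote the direct summand on which $\prod_{0\le l\le p}(\sigma-2^l)$ is nilpotent. By Lemma \ref{lem:sigma}, $\sE^{[p]}(\tau)$ converges to $\sP_{\le p}H^*(\tJ_\tau)$.

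\emph{Step 1: a nodal test point.} Every plane curve singularity has a $\delta$-constant deformation with only nodes \cite{DH}. So we can choose $\theta\in B'$ such that $C'_\theta$ is rational with $g'$ nodes and $D'_\theta$ is reduced, where $g'$ is the arithmetic genus of $C'$. Let $C''$ be obtained from $C_\theta$ by normalizing these nodes. It has arithmetic genus $g-g'$. The pairs given by $C_\theta$, $C'_\theta$ and $C''$ are good by Proposition \ref{prop:nondeg}.

The fibers of $\phi_d$ over $\J'_\theta$ are copies of $\tJ''_{=d}$. The sheaves $\cS$ are constant near $\J'_\theta$. So the stalks of the pieces of $\cG_d$ add up to $\Gr^WH^*_c(\tJ''_{=d})$. In particular, each $L$ is $\Q(-j)$ for some $j$. By \eqref{eq:graded} and \eqref{eq:HL} for $C''$,
\begin{equation}\label{eq:mean}
 \text{the mean of $d+j$ over the pieces of excess $e$, weighted by rank, is $g-g'$.}
\end{equation}
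We also have $\tJ_{\theta,=r}=\coprod_d\tJ''_{=d}\times\J'_{\theta,=r-d}$. Applying \eqref{eq:graded} to the three curves gives
\[
 \dim H^*(\tJ_\theta)=\dim H^*(\J'_\theta)\cdot\sum_d\dim H^*_c(\tJ''_{=d})=\dim\sE_1(\theta).
\]
Hence $\sE(\theta)$ degenerates at its first page.

\emph{Step 2: reduction to perverse sheaves.} Let $\cP^e$ be the sum of the perverse cohomology sheaves of $K^e$ on $B'$. It is a sum of terms $K'_{p'}(\cS)(-j)$, where $K'_{p'}(\cS)$ is the summand of $K'_{p'}$ attached to $\cS$. If the piece belongs to $\cG_d$, give this term the \emph{level} $p'+d+j$. Let $\cP^{e,>p}$ be the sum of the terms of level greater than $p$. In Step 3 we prove that
\begin{equation}\label{eq:star}
 \cP^{e,[p]}\longrightarrow\cP^e/\cP^{e,>p}\quad\text{is an isomorphism for all $e$ and $p$.}
\end{equation}

Let $\tau$ be $0$ or $\theta$, so that $(C'_\tau,D'_\tau)$ is good. Then $\sE_1(\tau)$ is Hodge--Tate and surjects onto $\sE_1^{\le r}(\tau)$. Filter $H^*(K^e_\tau)$ by the perverse filtration of $K^e$ on $B'$. The associated graded is $H^*(\cP^e_\tau)$, and $\sE_1^{[p]}$ induces the subspace $H^*(\cP^{e,[p]}_\tau)$.

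Now fix the weight $2k$. On the summand of one piece, the kernel of $\sE_1\to\sE_1^{\le r}$ is $\sQ^{>r-d}\Gr^W_{2k-2j}H^*(\J'_\tau,\cS)$. By goodness, it induces exactly the graded pieces with $p'>(k-j)+(r-d)$. So the kernel induces the terms of level greater than $k+r$.

Two subspaces that induce complementary subspaces on an associated graded are complementary. Thus \eqref{eq:star} implies that
\[
 \Gr^W_{2k}\sE_1^{[k+r]}(0)\longrightarrow\Gr^W_{2k}\sE_1^{\le r}(0)
\]
is an isomorphism. The map on abutments is then an isomorphism too, and this is \eqref{eq:main}.

\emph{Step 3: proof of \eqref{eq:star}.} Put $H=\Gr^WH^*(\tJ_\theta)$ and $\Lambda^{>p}=\bigoplus_k\sQ^{>p-k}\Gr^W_{2k}H^*(\tJ_\theta)$. Since $C_\theta$ is good, $H=\sP_{\le p}\oplus\Lambda^{>p}$ for all $p$. By Step 1, the tower filters $H$ with subquotients $H^e=\Gr^WH^*(K^e_\theta)$. The spectral sequence $\sE^{\le r}(\theta)$ also degenerates, since its first page is a quotient of $\sE_1(\theta)$. So by Step 2, $\Lambda$ induces on $H^e$ a filtration whose jumps are the levels. Similarly, $\sP_{\le p}$ induces $H^{e,[p]}$.

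On $H^e$ both filtrations have mean jump $g$. For $\Lambda$ this follows from \eqref{eq:mean}, since the mean of $p'$ on $H^*(\J'_\theta)$ is $g'$. For $\sP$, hard Lefschetz over $B$ identifies the eigensummands of $K$ for $2^{g-l}$ and $2^{g+l}$, up to $[2l](l)$. These isomorphisms and their inverses extend by zero to $K$, and then to the tower. So they preserve the filtration by excess.

Let $H^e$ be the first nonzero step of this filtration, a subspace of $H$. There $\sP_{\le p}\cap\Lambda^{>p}=0$, so
\[
 \dim\sP_{\le p}H^e\le\dim H^e/\Lambda^{>p}H^e\qquad\text{for all }p.
\]
Equality of the means forces equality for every $p$. So the filtrations are opposite on $H^e$, and hence on $H/H^e$. Repeating the argument, they are opposite on every $H^e$.

The variety $\J'_\theta$ is homeomorphic to a product of nodal cubics. By \eqref{eq:graded}, its perverse filtration is the filtration by degree. So each $K'_{p'}$ has its stalk at $\theta$ in a single degree, and $H^*(K^e_\theta)=H^*(\cP^e_\theta)$. We have thus shown that the map in \eqref{eq:star} is an isomorphism on stalks at $\theta$.

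By semisimplicity, its kernel and cokernel are sums of twisted summands of the $K'_{p'}$, and their stalks at $\theta$ vanish. A nonzero summand has full support by Lemma \ref{lem:support}, so its stalk contains the invariants of the local monodromy. These are nonzero, because the local monodromy at $\theta$ is generated by commuting unipotent Picard--Lefschetz transformations. Hence the kernel and cokernel vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Realize $(R,x)$ on a rational pair with no other singular point. Since the germ is single-sloped, finitely many toric transforms turn this pair into $\mathbb P^1$ with a reduced divisor. The coordinates at each step may be taken algebraic, because the transform is unchanged by perturbations of high order. For the last pair $\tJ$ is a finite set, so that pair is good. By Proposition \ref{prop:step}, so is the original one. Passing to summands of $\cS_D$ gives \eqref{eq:main} for every $\nu$.

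In particular, all restrictions $H^*(\J^\nu)\to H^*(\J^\nu_{\le r})$ are surjective. The long exact sequences of the gap strata therefore break into short ones, which gives \eqref{eq:graded}.
\end{proof}

\begin{cor}\label{cor:hilb}
For every irreducible plane curve germ $R$, the punctual Hilbert schemes have Hodge--Tate cohomology, and
\[
 \dim\Gr^W_{2k}H^i\bigl(\Hilb^{k+r}(R)\bigr)=\dim\Gr^W_{2k}H^i\bigl(\Quot^r_R(S)\bigr)\qquad\text{for all }i,k,r.
\]
\end{cor}
\begin{proof}
We have $\Quot^r_R(S)\cong\J_{\le r}$. By Theorem \ref{thm:main}, it suffices to show that $H^*(\Hilb^l(R))$ and $\sP_{\le l}H^*(\J)$ have the same Hodge numbers in each degree. Let $C$ be the rational curve whose only singularity is $R$. The Macdonald formula \cite{MY,MS} gives
\[
 H^*(C^{[l]})\cong\bigoplus_{j\ge0,\ p+j\le l}\gr^\sP_pH^{*-2j}(\J)(-j).
\]
The Gysin map of the divisor $C^{[l-1]}+\infty\subset C^{[l]}$ is injective in cohomology, by Rennemo's Weyl algebra relations \cite{Re}. So $(C\setminus\infty)^{[l]}$ has the Hodge numbers of $\sP_{\le l}H^*(\J)$. This space maps properly to $\operatorname{Sym}^l(C\setminus\infty)$, which is homeomorphic to $\C^l$. The direct image of $\Q$ is constructible for the conic stratification by the multiplicity of the singular point. Its cohomology is therefore its stalk at the origin, which is $H^*(\Hilb^l(R))$.
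\end{proof}

\begin{ex}[The spherical $y^3-x^3$ case]\label{ex:triple}
Here $g=3$. By \cite{Kiv20}, the unflagged summand of $\sB$ is
\[
 \Delta^{-1}\bigcap_{\alpha<\beta}(X_\alpha-X_\beta,\ \xi_\alpha-\xi_\beta),
\]
which is visibly homogeneous for $\rho$. In the difference variables, the intersection is the ideal of three skew lines in $\mathbb P^3$. In the monomials $q^rt^{3-k}$, the terms of its minimal resolution are
\[
 qt+q^3+q^2t+qt^2+t^3,\qquad 2qt(q^2+qt+t^2),\qquad q^2t^2(q+t).
\]
Formula \eqref{eq:koszul} and Theorem \ref{thm:main} give the following table for $H^*(\J)$.
\begin{center}\small
\begin{tabular}{@{}l cccccccccc@{}}\toprule
degree $i$ & 0&1&2&2&3&4&4&4&5&6\\
half weight $k$ & 0&0&1&0&1&2&2&1&2&3\\
gap $r$ & 0&1&1&2&2&1&2&3&3&3\\
perversity $k+r$ & 0&1&2&2&3&3&4&4&5&6\\\midrule
dimension & 1&2&1&1&2&1&1&1&2&1\\\bottomrule
\end{tabular}
\end{center}
The line $W_0H^2(\J)$ lies in both $\sP_{\le2}$ and $\sQ^{>1}$. So the decomposition with half the degree in place of half the weight fails here, even in even degree.
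\end{ex}

\end{document}
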